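\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Gram spectrahedra are universal]{Every compact spectrahedron is a Gram spectrahedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Testing whether a polynomial is a sum of squares reduces to semidefinite feasibility. We prove the converse. Every compact spectrahedron is affinely isomorphic to the Gram spectrahedron of an explicit biquadratic form, whose number of variables is linear in the dimensions of the pencil. The form vanishes on a prescribed variety. It follows that (a) recognizing sums of squares is polynomial-time equivalent to general semidefinite feasibility, (b) rational certificates may need exponentially many bits even without constraints, and (c) sums of squares always descend from a real number field $K$ to $\Q$ only if $K$ is totally real, which answers a question of Scheiderer. All three statements hold already for positive definite quartic forms.
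\end{abstract}

\keywords{Sums of squares; Gram spectrahedra; inverse optimization; semidefinite feasibility; rational certificates}
\subjclass{90C22 90C23 14P10 11E25 68Q17}

\maketitle

\section{Introduction}

Let $f$ be a form of degree four and let $\bv(\x)$ be the vector of all monomials of degree two. Then $f$ is a sum of squares (s.o.s.) if and only if its {\it Gram spectrahedron}
\begin{equation}\label{gram}
\G(f):=\{\,Q\succeq0\::\:f=\bv^TQ\,\bv\,\}
\end{equation}
is nonempty \cite{clr}. So the basic test of polynomial optimization is an instance of the {\it semidefinite feasibility problem} (SDFP): given rational symmetric matrices $B_0,\ldots,B_m$, decide whether
\begin{equation}\label{sdp}
S:=\{\,t\in\R^m\::\:B(t):=B_0+t_1B_1+\cdots+t_mB_m\succeq0\,\}
\end{equation}
is nonempty. In the Turing model, SDFP is not known to be in NP \cite{ramana}. It is at least as hard as PosSLP, the problem of deciding the sign of an integer given by an arithmetic circuit \cite{tv}, and as simple stochastic games \cite{bls}. However, (\ref{gram}) is a very special program. It is bounded, and each entry of $Q$ occurs in exactly one linear equation. It is therefore natural to ask whether recognizing sums of squares is easier than SDFP.

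{\bf Earlier work.} O'Donnell \cite{odonnell}, and then Raghavendra and Weitz \cite{rw}, found s.o.s. proofs that need exponentially many bits. Their examples put the difficulty into the {\it constraints}. Conditions for polynomial-time computability are given in \cite{rw,gps}, and upper bounds on the size of rational certificates in the interior of the s.o.s. cone in \cite{ms}. Slot, Steurer and Wiedmer \cite[\S1.4]{ssw} record that the precise complexity of s.o.s. relaxations is unknown. For the test (\ref{gram}) itself we know of no published hardness result.

A parallel question is arithmetic. Sturmfels asked whether a rational polynomial that is s.o.s. over $\R$ is s.o.s. over $\Q$. Hillar \cite{hillar} proved that sums of squares descend to $\Q$ from every totally real number field. Scheiderer \cite{sch} found the first counterexamples to Sturmfels' question, and asked in \cite[\S5]{sch} which other conditions on a number field guarantee descent. Laplagne showed that descent fails for $\Q(\sqrt[3]{2})$ \cite{lap1}, and gave a positive definite counterexample to Sturmfels' question \cite{lap2}. The geometry of (\ref{gram}) has been studied mainly for particular families of forms; see \cite{cpsv,mayer}.

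The obstacle to encoding (\ref{sdp}) in (\ref{gram}) is that $f$ only {\it translates} the affine space of Gram matrices. Its direction is fixed by the relations among monomials. To get around this we prescribe zeros of $f$, which resembles Lasserre's {\it inverse polynomial optimization} \cite{lasserre}. There one prescribes a minimizer and the degree of an optimality certificate, and treats the criterion as the unknown. Two features of that work have analogues here. First, evaluating the certificate at the prescribed minimizer forces squares to vanish there. Second, a criterion can be corrected by pure powers of the variables, because these dominate all other monomials (see also \cite{ln}). We prescribe a whole variety of minimizers, chosen so that the remaining freedom in the certificate is exactly the pencil $B(t)$.

{\bf Contribution.} Theorem \ref{main} associates with every bounded set (\ref{sdp}), given by $n\times n$ matrices, an explicit biquadratic form $b$ in $4n+3m+4$ variables such that
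\[\G(b)\ \mbox{ is affinely isomorphic to }\ S.\]
The isomorphism respects rationality and shifts all ranks by a constant. Statements of this type are known in linear programming, for instance for three-way transportation polytopes \cite{do}. Theorem \ref{pd} then replaces $b$ with a positive definite quartic form. We obtain the following.
\begin{itemize}
\item Recognizing sums of squares is polynomial-time equivalent to SDFP, even for positive definite quartic forms. So is recognizing s.o.s.-convexity. Deciding whether $k$ squares suffice is $\exists\R$-complete.
\item There are positive definite quartic forms with small coefficients that are s.o.s. over $\Q$, but all of whose rational certificates have size exponential in the number of variables.
\item Hillar's condition is necessary: descent fails for {\it every} real number field that is not totally real.
\end{itemize}
We do not decide whether SDFP is in P. The result is that the s.o.s. test is in P (or in NP) if and only if SDFP is.

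Section \ref{prelim} fixes notation and describes the inverse problem. Section \ref{mainsec} contains the two constructions, and Section \ref{conseq} their consequences and some examples.

\section{Notation, definitions and preliminaries}\label{prelim}

\subsection{Notation and definitions}
We write $\Vert\cdot\Vert$ for the Euclidean norm of a vector and the spectral norm of a matrix. We write $\Vert\cdot\Vert_1$ for the sum of the absolute values of the entries of a matrix or of the coefficients of a polynomial. The cross product on $\R^3$ is denoted by $\times$. A form is {\it biquadratic} if its variables split into two groups and it is homogeneous of degree two in each. An affine map is {\it defined over $\Q$} if its coefficients are rational.

\subsection*{Gram matrices}
A symmetric matrix $Q$ with $f=\bv^TQ\bv$ is a {\it Gram matrix} of $f$. We identify a quadratic form $q$ with its coefficient vector, so that $f=\sum_iq_i^2$ corresponds to $Q=\sum_iq_iq_i^T$. Thus $f$ is a sum of $k$ squares if and only if $\G(f)$ contains a matrix of rank at most $k$. The set $\G(f)$ is compact. Indeed, integration over the unit sphere shows that $\langle Q,\int\bv\bv^T\rangle$ is constant on it, and $\int\bv\bv^T\succ0$.

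A number field is {\it real} if it has a real embedding, and {\it totally real} if all its embeddings are real. The next lemma is standard.

\begin{lem}\label{field}
Let $K$ be a real number field and let $f$ be a rational quartic form. Then $f$ is s.o.s. in $K[\x]$ if and only if it has a Gram matrix $Q$ with entries in $K$ such that $\sigma(Q)\succeq0$ for every real embedding $\sigma$ of $K$.
\end{lem}
\begin{proof}
Let $f=\sum_iq_i^2$ over $K$. Since $K$ is real, the $q_i$ are quadratic forms, and $Q=\sum_iq_iq_i^T$ has the required property. Conversely, diagonalize $Q$ by a congruence over $K$. The diagonal entries are nonnegative under every real embedding, so they are sums of squares in $K$ by Artin's theorem.
\end{proof}

\subsection{The inverse problem for a set of minimizers}
Let $V\subset\R^\nu$ contain the origin. Consider the following inverse problem: find the quartic forms $f$ for which every $\x^*\in V$ is a global minimizer on $\R^\nu$, certified by $f-f(\x^*)$ being s.o.s. Since $0\in V$, these are the s.o.s. forms that vanish on $V$.

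Let the entries of the vector $\bu=E\bv$ be a basis of the space of quadratic forms that vanish on $V$. Define the space of {\it relations}
\[\mathcal{R}:=\{\,G=G^T\::\:\bu^TG\,\bu=0\ \mbox{ identically}\,\}.\]

\begin{lem}\label{inverse}
The solutions of the inverse problem are the forms $\bu^TG\bu$ with $G\succeq0$. Moreover, let $f=\bu^TG_0\bu$ with $G_0$ any symmetric matrix. Then $G\mapsto E^TGE$ is a rank-preserving bijection from $\{G\in G_0+\mathcal{R}:G\succeq0\}$ onto $\G(f)$.
\end{lem}
\begin{proof}
Let $f$ vanish on $V$ and let $Q\in\G(f)$. For $\x\in V$ we have $\bv(\x)^TQ\bv(\x)=0$, hence $Q\bv(\x)=0$. So every column of $Q$, read as a quadratic form, vanishes on $V$ and lies in the range of $E^T$. As $E^T$ is injective, $Q=E^TGE$ for a unique symmetric $G$. This $G$ is positive semidefinite, has the same rank as $Q$, and satisfies $f=\bu^TG\bu$. Conversely, every $G\succeq0$ with $f=\bu^TG\bu$ gives $E^TGE\in\G(f)$. Both statements follow.
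\end{proof}

So the minimizers determine the direction $\mathcal{R}$, and the criterion determines the translation $G_0$. It remains to find $V$ with a prescribed $\mathcal{R}$.

\section{Main result}\label{mainsec}

\subsection{A prescribed variety of minimizers}
Fix $m,n\geq1$ and real symmetric $n\times n$ matrices $A_1,\ldots,A_m$. We use two groups of variables,
\[s\in\R,\quad Z\in\R^{n\times3},\quad\omega_1,\ldots,\omega_m\in\R^3\qquad\mbox{and}\qquad y\in\R^n,\quad\eta\in\R^3,\]
which makes $4n+3m+4$ variables in all. Put
\begin{equation}\label{defp}
p_0:=Z\eta\in\R^n,\qquad p_k:=\omega_k\times\eta-Z^TA_ky\in\R^3,\quad k=1,\ldots,m.
\end{equation}
These vectors satisfy
\begin{equation}\label{syz}
y^TA_k\,p_0+\eta^Tp_k=0,\qquad k=1,\ldots,m.
\end{equation}
Form the column vectors $\ba:=(y,\eta)$, $\bp:=(p_0,\ldots,p_m)$ and $\bu:=(s\ba,\bp)$. The entries of $\bu$ are bilinear in the two groups. Let $V$ be their common real zero set.

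We will twice use the following fact, for $M\in\R^{3\times n}$ and $N\in\R^{3\times3}$:
\begin{equation}\label{par}
My+N\eta\in\R\eta\ \mbox{ for all $y$ and all $\eta\neq0$}\quad\Longrightarrow\quad M=0,\ \ N\in\R I.
\end{equation}
Indeed, $y=0$ shows that every nonzero vector is an eigenvector of $N$, so $N$ is scalar. Then $My$ lies on every line through the origin, so $M=0$.

\begin{lem}\label{ideal}
Every quadratic form that vanishes on $V$ is a linear combination of the entries of $\bu$.
\end{lem}
\begin{proof}
Let $q$ vanish on $V$. The set $V$ contains the two subspaces on which one group of variables is zero. Hence $q$ is bilinear in the two groups. After subtracting a combination of the entries of $s\ba$, we may assume that $q$ does not involve $s$.

Fix $k\geq1$ and write the part of $q$ that involves $\omega_k$ as $\omega_k^T(My+N\eta)$. For all $y$ and $\eta$, the point with $s=0$, $Z=0$, $\omega_k=\eta$ and $\omega_j=0$ for $j\neq k$ lies in $V$. So $\eta^TMy+\eta^TN\eta=0$ identically, that is, $M=0$ and $N$ is skew-symmetric. Therefore this part of $q$ equals $c_k^T(\omega_k\times\eta)$ for some $c_k\in\R^3$. After subtracting $\sum_kc_k^Tp_k$ we may assume that
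\[q=\sum_{i=1}^nz_i^T(M_iy+N_i\eta),\]
where $z_1^T,\ldots,z_n^T$ are the rows of $Z$.

Now let $\eta\neq0$, let $y$ be arbitrary and let $Z\eta=0$. Each vector $Z^TA_ky$ is orthogonal to $\eta$, so it equals $\omega_k\times\eta$ for some $\omega_k$. With $s=0$ this gives a point of $V$. Hence $q=0$ whenever all the $z_i$ are orthogonal to $\eta$, which means that $M_iy+N_i\eta\in\R\eta$ for every $i$. By (\ref{par}), $q$ is a combination of the entries $z_i^T\eta$ of $p_0$.
\end{proof}

Next we show that (\ref{syz}) accounts for all relations. For $\tau\in\R^m$, let $\tau^T\otimes I_3$ be the $3\times3m$ matrix $[\tau_1I_3,\ldots,\tau_mI_3]$.

\begin{lem}\label{rel}
The entries of $\bu$ are linearly independent, and
\[\mathcal{R}=\left\{\left[\begin{array}{cc}0&T\\T^T&0\end{array}\right]\::\:
T=\left[\begin{array}{cc}\sum_{k=1}^m\tau_kA_k&0\\0&\tau^T\otimes I_3\end{array}\right],\ \tau\in\R^m\right\}.\]
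\end{lem}
\begin{proof}
These matrices are relations by (\ref{syz}). Conversely, let
\[s^2\,\ba^TG_1\ba+2s\,\ba^TT\bp+\bp^TG_2\bp=0\]
identically, with $G_1$ and $G_2$ symmetric. Comparing powers of $s$ shows that all three terms vanish. In particular $G_1=0$.

Let $c=(c_0,\ldots,c_m)\in\R^n\times(\R^3)^m$ have at most two nonzero coordinates. Then some unit vector $\eta$ is orthogonal to $c_1,\ldots,c_m$. The choice $y=0$, $Z=c_0\eta^T$ and $\omega_k=\eta\times c_k$ gives $\bp=c$. So $c^TG_2c=0$ for all such $c$, and hence $G_2=0$.

Finally write $\ba^TT\bp=\sum_{k=0}^m(M_ky+N_k\eta)^Tp_k$. For $k\geq1$ the coefficient of $\omega_k$ is $\eta\times(M_ky+N_k\eta)$, and it must vanish. By (\ref{par}), $M_k=0$ and $N_k=\tau_kI_3$ for some $\tau_k\in\R$. By (\ref{syz}), what remains is
\[\Big(M_0y+N_0\eta-\sum_{k=1}^m\tau_kA_ky\Big)^TZ\eta=0.\]
Hence $N_0=0$ and $M_0=\sum_k\tau_kA_k$, so $T$ has the stated form.

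If $c^T\bu=0$ identically, then $cc^T\in\mathcal{R}$. Every relation has zero diagonal, so $c=0$.
\end{proof}

\subsection{Universality}
Given one more symmetric matrix $A_0$, define the biquadratic form
\begin{equation}\label{defb}
b:=s^2\big(\Vert y\Vert^2+\Vert\eta\Vert^2\big)+2s\,y^TA_0Z\eta+\Vert Z\eta\Vert^2+\sum_{k=1}^m\Vert\omega_k\times\eta-Z^TA_ky\Vert^2.
\end{equation}

\begin{thm}\label{main}
Let $S$ be as in (\ref{sdp}), with real symmetric $n\times n$ matrices $B_k$. Assume that $S$, which may be empty, lies in the open ball $\Vert t\Vert<R$. Put
\[\theta:=\Big(1+\Vert B_0\Vert_1+R\sum_{k=1}^m\Vert B_k\Vert_1\Big)^{-1},\qquad A_0:=I-\theta B_0,\qquad A_k:=-\theta RB_k\quad(k\geq1),\]
and let $b$ be as in (\ref{defb}). There is an injective affine map $\Phi$ from $\R^m$ to the Gram matrices of $b$ such that:

{\rm (a)} $\Phi(S)=\G(b)$.

{\rm (b)} $\rank\Phi(t)=\rank B(t)+n+3m+3$ for all $t\in S$.

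{\rm (c)} For each $k$, one fixed entry of $\Phi(t)$ equals $t_k/R$.

{\rm (d)} If $R$ and the $B_k$ are rational, then $b$ and $\Phi$ are defined over $\Q$ and can be computed in polynomial time.
\end{thm}
\begin{proof}
For $\tau\in\R^m$ let $A(\tau):=A_0+\sum_k\tau_kA_k$ and
\[T(\tau):=\left[\begin{array}{cc}A(\tau)&0\\0&\tau^T\otimes I_3\end{array}\right],\qquad
G(\tau):=\left[\begin{array}{cc}I_{n+3}&T(\tau)\\T(\tau)^T&I_{n+3m}\end{array}\right].\]
Then $b=\bu^TG(0)\bu$. By Lemma \ref{rel}, $G(0)+\mathcal{R}=\{G(\tau):\tau\in\R^m\}$. By Lemmas \ref{ideal} and \ref{rel}, the entries of $\bu$ are a basis of the quadratic forms that vanish on $V$, so Lemma \ref{inverse} applies. The Schur complement of $I_{n+3m}$ in $G(\tau)$ is
\begin{equation}\label{schur}
I-T(\tau)T(\tau)^T=\diag\big(I-A(\tau)^2,\ (1-\Vert\tau\Vert^2)I_3\big).
\end{equation}
Therefore, for arbitrary symmetric $A_0,\ldots,A_m$,
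\begin{equation}\label{contr}
\G(b)=\{\,E^TG(\tau)E\::\:\Vert\tau\Vert\leq1,\ \Vert A(\tau)\Vert\leq1\,\}.
\end{equation}
Define $\Phi(t):=E^TG(t/R)E$. Then (d) is clear.

(a) We have $A(\tau)=I-\theta B(R\tau)$. If $\Vert\tau\Vert\leq1$ then $\theta\Vert B(R\tau)\Vert<1$, so $A(\tau)\succ0$. For such $\tau$, the condition $\Vert A(\tau)\Vert\leq1$ is thus equivalent to $B(R\tau)\succeq0$. Since $S$ lies in the ball of radius $R$, (\ref{contr}) gives (a).

(b) Let $t\in S$ and $\tau=t/R$. Then $\Vert\tau\Vert<1$, and $I-A(\tau)^2=\theta B(t)(I+A(\tau))$ with $I+A(\tau)$ invertible. So the matrix (\ref{schur}) has rank equal to $\rank B(t)+3$.

(c) The monomials $s\eta_1$ and $\omega_{k2}\eta_3$ each occur in exactly one entry of $\bu$, with coefficient one. These are the first entries of $s\eta$ and of $p_k$. The corresponding entry of $\Phi(t)$ is $t_k/R$. In particular $\Phi$ is injective.
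\end{proof}

Since every Gram spectrahedron is compact, Theorem \ref{main} characterizes them: up to affine isomorphism, the Gram spectrahedra of quartic forms are exactly the compact spectrahedra.

\subsection{A correction by pure powers}
The form $b$ has many zeros, and one might suspect that these are the source of any difficulty. We now remove them. For every quartic form $f$ we have
\begin{equation}\label{dom}
f(\x)+\Vert f\Vert_1\sum_ix_i^4\geq0,
\end{equation}
because $\vert\x^\alpha\vert\leq\sum_ix_i^4$ when $\vert\alpha\vert=4$. A correction of this kind, as in \cite{lasserre,ln}, changes the Gram spectrahedron. So we multiply it by a positive form that a suitable pseudo-moment functional does not see. In four new variables, let
\begin{align*}
W(w):={}&(w_1w_2-w_3w_4)^2+(w_2w_3-w_1w_4)^2+(w_1w_3-w_2w_4)^2\\
&+(w_1^2+w_2^2+w_3^2-4w_4^2)^2.
\end{align*}
Let $L$ be the linear functional on quartic forms in $w$ given by
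\[L(w_i^4)=2\ \ (i\leq3),\quad L(w_4^4)=\tfrac34,\quad L(w_i^2w_j^2)=1\ \ (i\neq j),\quad L(w_1w_2w_3w_4)=1,\]
and by $L=0$ on all other monomials. Positive definite forms on the boundary of the s.o.s. cone are well known (see \cite{blek}). We only need this explicit one.

\begin{lem}\label{gadget}
There is a rational $\kappa>0$ with $W\geq\kappa\sum_kw_k^4$. Moreover $L(h^2)\geq0$ for every quadratic form $h$, and $L$ vanishes on each of the four squares in $W$.
\end{lem}
\begin{proof}
Let $W(w)=0$. If $w_4=0$, the last square gives $w=0$. Otherwise we may assume $w_4=1$. The first three squares then give $w_1^2=w_2^2=w_3^2=w_1w_2w_3=:\pi$. Hence $\pi^3=\pi^2$, so $3\pi\in\{0,3\}$, whereas the last square requires $3\pi=4$. Thus $W$ is positive definite, and $\kappa$ exists by compactness.

For $h=\sum_ic_iw_i^2+\sum_{i<j}c_{ij}w_iw_j$ put $e_i:=c_i+c_4/4$ for $i\leq3$. Expanding gives
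\[L(h^2)=(c_{12}+c_{34})^2+(c_{23}+c_{14})^2+(c_{13}+c_{24})^2+\sum_{i=1}^3e_i^2+\Big(\sum_{i=1}^3e_i\Big)^2.\]
This is nonnegative, and it is zero for the four quadratic forms that define $W$.
\end{proof}

\begin{thm}\label{pd}
Let $f$ be a rational quartic form in $\nu$ variables and let $\lambda:=(1+\Vert f\Vert_1)/\kappa$. For a $\nu\times4$ matrix $X$ of variables, with columns $X_{\bullet k}$ and rows $X_{i\bullet}$, put
\begin{equation}\label{hatf}
\hat f(X):=\sum_{k=1}^4f(X_{\bullet k})+\lambda\sum_{i=1}^\nu W(X_{i\bullet}).
\end{equation}
Then:

{\rm (a)} $\hat f(X)\geq\sum_{i,k}X_{ik}^4$.

{\rm (b)} There are affine maps $\Psi$ and $\Pi$, defined over $\Q$, with $\Psi(\G(f))\subset\G(\hat f)$ and $\Pi(\G(\hat f))\subset\G(f)$. In particular $\hat f$ is s.o.s. if and only if $f$ is.

{\rm (c)} Each entry of $\Pi(\hat Q)$ is a linear combination of at most $256$ entries of $\hat Q$, with coefficients in $\frac1{27}\mathbb{Z}$.
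\end{thm}
\begin{proof}
(a) Use Lemma \ref{gadget} for each row, and then (\ref{dom}) for each column.

(b) Given $Q$, substitute $f=\bv^TQ\bv$ and the four squares of $W$ in (\ref{hatf}). This gives a Gram matrix $\Psi(Q)$ of $\hat f$, which is positive semidefinite if $Q$ is.

For the other direction, substitute $X=\x w^T$:
\begin{equation}\label{subst}
\hat f(\x w^T)=f(\x)\sum_kw_k^4+\lambda\,W(w)\sum_ix_i^4.
\end{equation}
Applying $L$ in the variables $w$ to (\ref{subst}) gives $\frac{27}4f(\x)$, because $L(W)=0$. Let $\hat\bv(X)$ be the vector of quadratic monomials in $X$. Then $\hat\bv(\x w^T)=\sum_{\vert\alpha\vert=2}w^\alpha C_\alpha\bv(\x)$ for certain $0/1$ matrices $C_\alpha$. Define
\[\Pi(\hat Q):=\frac4{27}\sum_{\vert\alpha\vert=\vert\beta\vert=2}L(w^{\alpha+\beta})\,C_\alpha^T\hat Q\,C_\beta.\]
If $\hat Q$ is a Gram matrix of $\hat f$, then $\Pi(\hat Q)$ is a Gram matrix of $f$ by the above. By Lemma \ref{gadget}, the matrix $(L(w^{\alpha+\beta}))_{\alpha,\beta}$ is a sum of matrices $cc^T$. Hence $\Pi(\hat Q)$ is a positive combination of matrices $C^T\hat QC$ with $C=\sum_\alpha c_\alpha C_\alpha$, and so $\hat Q\succeq0$ implies $\Pi(\hat Q)\succeq0$.

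(c) A monomial $x_ix_j$ comes from at most $16$ monomials $X_{ik}X_{jl}$, and $4L$ takes integer values on monomials.
\end{proof}

\section{Consequences}\label{conseq}

\subsection{Complexity}
All inputs are rational and written in binary. Recall that $f$ is {\it s.o.s.-convex} if $\xi^T\nabla^2f(\x)\,\xi$ is s.o.s. in $(\x,\xi)$. We use the following bound \cite{pk}: there is a polynomial $P$ such that every feasible instance of SDFP of bit size $\ell$ has a solution with $\max_k\vert t_k\vert\leq2^{2^{P(\ell)}}$.

\begin{thm}\label{complete}
Each of the following problems is equivalent to SDFP under polynomial-time many-one reductions.

{\rm (a)} Is a given biquadratic form s.o.s.?

{\rm (b)} Is a given quartic form $f$, known to satisfy $f\geq\sum_ix_i^4$, s.o.s.?

{\rm (c)} Is a given quartic form s.o.s.-convex?

{\rm (d)} For any fixed $d\geq2$ and $f$ as in {\rm (b)}: does the minimizer $0$ of $f$ on the unit box have a Putinar certificate $f=\sigma_0+\sum_i\sigma_i(1-x_i^2)$, with s.o.s. weights and all terms of degree at most $2d$?
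\end{thm}
\begin{proof}
Each problem is a semidefinite feasibility problem of polynomial size. We prove the converse reductions.

(a) Given an instance (\ref{sdp}) of bit size $\ell$, let $N:=P(\ell)$ and $r_0:=1/2$. Using Khachiyan's chain of squares, consider the system
\[r_NB_0+\sum_{k=1}^mt_kB_k\succeq0,\qquad\left[\begin{array}{cc}1&r_{j-1}\\r_{j-1}&r_j\end{array}\right]\succeq0\quad(j=1,\ldots,N)\]
in the variables $(t,r_1,\ldots,r_N)\in[-1,1]^{m+N}$. Any solution has $r_N>0$, and then $t/r_N\in S$. Conversely, if $S\neq\emptyset$, take $t^*\in S$ within the above bound and put $r_j=2^{-2^j}$ and $t=r_Nt^*$. So the system is feasible if and only if $S\neq\emptyset$. Together with the box constraints, it is given by one block diagonal pencil. Apply Theorem \ref{main} with $R=m+N+1$.

(b) Apply Theorem \ref{pd} to the form obtained in (a).

(c) We adapt the construction of Ahmadi, Olshevsky, Parrilo and Tsitsiklis \cite{aopt}. For a biquadratic form $b(x,y)$ let $h:=b+\Vert b\Vert_1(\Vert x\Vert^4+\Vert y\Vert^4)$. Half of the Hessian form of $h$ in the direction $(\xi,\zeta)$ equals
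\[b(\xi,y)+b(x,\zeta)+c+\Vert b\Vert_1\Big(2\sum_{i,k}(x_i\xi_k)^2+2\sum_{j,l}(y_j\zeta_l)^2+4(x^T\xi)^2+4(y^T\zeta)^2\Big).\]
Here $c$ is a combination of products $(x_i\xi_k)(y_j\zeta_l)$, and $\Vert c\Vert_1\leq4\Vert b\Vert_1$. The sum of the last two terms is a diagonally dominant quadratic form in the monomials $x_i\xi_k$ and $y_j\zeta_l$, plus two squares, so it is s.o.s. Hence $h$ is s.o.s.-convex if $b$ is s.o.s. Conversely, setting $x=0$ and $\zeta=0$ leaves $b(\xi,y)$.

(d) If $f$ is s.o.s., take $\sigma_0=f$. Conversely, suppose that a certificate exists. The lowest degree homogeneous part of each nonzero term is a nonzero s.o.s., so these parts cannot cancel. Hence $f$ is the sum of those of degree four, and it is s.o.s.
\end{proof}

By \cite{tv,bls}, all four problems are at least as hard as PosSLP and as simple stochastic games.

\begin{rem}
For a form $f$, the bound $\sup\{\gamma:f-\gamma\mbox{ is s.o.s.}\}$ equals $0$ if $f$ is s.o.s. Otherwise it equals $-\infty$, as one sees from the terms of top degree. So {\it approximating} the unconstrained s.o.s. bound of a coercive quartic, to within any finite error, is as hard as exact semidefinite feasibility.
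\end{rem}

Recall that $\exists\R$ is the class of problems that reduce in polynomial time to the existential theory of the reals.

\begin{cor}\label{length}
Given a biquadratic form and an integer $k$, it is $\exists\R$-complete to decide whether the form is a sum of at most $k$ squares.
\end{cor}
\begin{proof}
Membership is clear, since $k$ may be capped by the size of the Gram matrices. Deciding whether polynomials of degree at most two have a common zero in the unit ball is $\exists\R$-complete \cite{schaefer}. With one slack variable we may replace the ball with the unit sphere. Write the polynomials as $(1,\x^T)F_i(1,\x^T)^T$. They have a common zero on the sphere if and only if
\[\{\,Y\succeq0\::\:Y_{00}=1,\ \operatorname{tr}Y=2,\ \langle F_i,Y\rangle=0\mbox{ for all }i\,\}\]
contains a matrix of rank one. If the linear equations have at most one solution, this can be decided directly. Otherwise, parametrize the solutions by a subset of the entries of $Y$. This gives a pencil $B(t)$ whose set (\ref{sdp}) lies in $[-2,2]^m$ and on which $B(t)\neq0$. Apply Theorem \ref{main}(a) and (b), with $k=n+3m+4$.
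\end{proof}

\subsection{Size of rational certificates}

\begin{thm}\label{size}
For every $N\geq2$ there is a positive definite quartic form in $O(N)$ variables, with coefficients of $O(\log N)$ bits, which is s.o.s. over $\Q$, and such that every rational matrix in its Gram spectrahedron has an entry of $\Omega(2^N)$ bits.
\end{thm}
\begin{proof}
We combine a chain of squares with its dual, an idea used in \cite{tv}. Let $r_0:=1/2$ and $\mu_N:=1$. Let $S$ be the set of $(r_j,\mu_{j-1},\rho_j)_{j=1}^N\in[0,1]^{3N}$ that satisfy, for all $j$,
\[\left[\begin{array}{cc}1&r_{j-1}\\r_{j-1}&r_j\end{array}\right]\succeq0,\qquad
\left[\begin{array}{cc}\rho_j&\mu_{j-1}/2\\\mu_{j-1}/2&\mu_j\end{array}\right]\succeq0,\qquad
r_N\leq\frac{\mu_0}2-\sum_{i=1}^N\rho_i.\]
Put $a_j:=2^{-2^j}$. The first family of constraints gives $r_N\geq a_N$. Testing the second family on the vectors $(1,-a_{j-1})$ gives $\rho_j\geq\mu_{j-1}a_{j-1}-\mu_ja_j$. Summing over $j$ and using the last constraint gives $r_N\leq a_N$. So $r_N=a_N$ on $S$. Moreover $S$ contains the rational point given by $r_j=a_j$, $\mu_{j-1}=2a_{j-1}\mu_j$ and $\rho_j=a_j\mu_j$.

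Apply Theorem \ref{main} with $R=3N$, and then Theorem \ref{pd}. The resulting form $\hat b$ has $O(N)$ variables and coefficients of $O(\log N)$ bits. The image of the rational point under $\Psi\circ\Phi$ is a rational matrix in $\G(\hat b)$, so $\hat b$ is s.o.s. over $\Q$ by Lemma \ref{field}. By Theorem \ref{main}(c), for every $\hat Q\in\G(\hat b)$ one entry of $\Pi(\hat Q)$ equals $2^{-2^N}/R$. If $\hat Q$ is rational, Theorem \ref{pd}(c) shows that the product of at most $256$ denominators of its entries is a multiple of $2^{2^N}$.
\end{proof}

A rational decomposition $\sum_ic_iq_i^2$ with $c_i\geq0$ yields a positive semidefinite Gram matrix whose bit size is polynomial in its own. So every such decomposition of $\hat b$ has $2^{\Omega(N)}$ bits.

\subsection{Descent to the rationals}

\begin{thm}\label{descent}
For a real number field $K$, the following are equivalent.

{\rm (a)} $K$ is totally real.

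{\rm (b)} Every rational polynomial that is s.o.s. over $K$ is s.o.s. over $\Q$.

{\rm (c)} Every positive definite rational quartic form that is s.o.s. over $K$ is s.o.s. over $\Q$.
\end{thm}
\begin{proof}
The implication (a)$\Rightarrow$(b) is Hillar's theorem \cite{hillar}, and (b)$\Rightarrow$(c) is trivial. Suppose that $K$ is not totally real. Let $e_0=1,e_1,\ldots,e_m$ be a basis of $K$ over $\Q$. The algebra $\mathcal{A}:=K\otimes_\Q\R$ is a product of copies of $\R$, one for each real embedding, and of at least one copy of $\mathbb{C}$. For $t\in\R^m$ let $\ell_t$ be the linear functional on $\mathcal{A}$ with $\ell_t(1)=1$ and $\ell_t(e_k)=t_k$. Consider the rational pencil
\begin{equation}\label{moment}
B(t):=\big(\ell_t(e_ie_j)\big)_{0\leq i,j\leq m}.
\end{equation}
Then $B(t)\succeq0$ if and only if $\ell_t$ is nonnegative on the squares of $\mathcal{A}$. Every complex number is a square. So this holds if and only if $\ell_t$ vanishes on the complex factors and is a convex combination of the real embeddings. Hence $S$ is the convex hull of the points $\sigma(e)$, where $e:=(e_1,\ldots,e_m)$ and $\sigma$ runs over the real embeddings. In particular $S$ is compact.

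The set $S$ has no rational point. Indeed, let $t$ be rational. By nondegeneracy of the trace form, $\ell_t(a)=\operatorname{Tr}_{K/\Q}(\beta a)$ on $K$ for some nonzero $\beta\in K$. On the complex factor that belongs to an embedding $\varphi$, the functional $\ell_t$ is then $z\mapsto2\operatorname{Re}(\varphi(\beta)z)$, which is not zero.

Apply Theorem \ref{main} with a rational $R$, and then Theorem \ref{pd}, to get a positive definite rational quartic form $\hat b$. The matrix $\hat Q:=\Psi(\Phi(e))$ has entries in $K$. Since both maps are defined over $\Q$, we have $\sigma(\hat Q)=\Psi(\Phi(\sigma(e)))\in\G(\hat b)$ for every real embedding $\sigma$. By Lemma \ref{field}, $\hat b$ is s.o.s. over $K$. If it were s.o.s. over $\Q$, then $\Pi$ and Theorem \ref{main}(c) would give a rational point of $S$. So (c) fails.
\end{proof}

\subsection{Illustrative examples and discussion}

\begin{ex}
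Take $n=m=1$, $A_0=2$ and $A_1=1$ in (\ref{defb}), and write $Z=z^T$. The conditions in (\ref{contr}) are $\vert\tau\vert\leq1$ and $\vert2+\tau\vert\leq1$, so $\tau=-1$. The only element of $\G(b)$ corresponds to
\[b=(sy+z^T\eta)^2+\Vert s\eta-\omega_1\times\eta+yz\Vert^2.\]
For $A_0>2$ the two intervals are disjoint, and $b$ is not s.o.s.
\end{ex}

\begin{ex}
For $K=\Q(\sqrt[3]{2})$ with its power basis, the pencil (\ref{moment}) is
\[B(t)=\left[\begin{array}{ccc}1&t_1&t_2\\t_1&t_2&2\\t_2&2&2t_1\end{array}\right],\]
and $S=\{(\sqrt[3]{2},\sqrt[3]{4})\}$. Theorem \ref{main} gives a rational biquadratic form in $22$ variables with exactly one positive semidefinite Gram matrix, of rank $13$. It is s.o.s. over $K$ but not over $\Q$. For this field the example in \cite{lap1} is much smaller. The advantage of our construction is that it works for all fields at once.
\end{ex}

\begin{ex}
A polytope in $\R^m$ with $n$ facets is given by a diagonal pencil. So it is affinely isomorphic to the full Gram spectrahedron of a biquadratic form in $4n+3m+4$ variables.
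\end{ex}

\section*{Conclusion}
Solving the inverse problem for the variety defined by $\bu=0$ shows that the set of s.o.s. certificates of a single quartic form can be any compact spectrahedron. Hence the s.o.s. test has the complexity of general semidefinite feasibility, and only totally real fields guarantee descent to $\Q$. Two questions remain. For positive definite forms we obtain maps in both directions rather than an isomorphism, and we do not know which spectrahedra occur exactly. Also, the forms of Theorem \ref{size} lie on the boundary of the s.o.s. cone, so our argument gives no lower bound for certificates in its interior.

\end{document}
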